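\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\simq}{\sim_{\Q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\step}[1]{\par\medskip\noindent\emph{Step #1.}}

\title{Finite generation of canonical rings of $p$-adic analytic spaces}
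\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the canonical ring of every smooth proper rigid analytic space over a $p$-adic field is finitely generated, and likewise for klt pairs. No algebraicity, projective reduction or other K\"ahler-type hypothesis is needed, although the corresponding statement for compact complex manifolds is false. We first derive a weak positivity property of the Iitaka fibration from Hodge--de Rham degeneration. We then use multiplier ideals to replace the analytic fibration by a single algebraic pluricanonical form on its base. This identifies the canonical ring, up to Veronese subrings, with that of a projective klt pair of log general type.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a complete non-archimedean extension of $\Q_p$ and let $X$ be a smooth proper rigid analytic space over $K$. The canonical ring
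\[R(X)=\bigoplus_{m\geq 0}H^0(X,\omega_X^{\otimes m})\]
has finite-dimensional graded pieces and is unchanged by modifications. If it is finitely generated, then $X$ has a canonical model $\Proj R(X)$, which is a projective variety however far $X$ is from being algebraic.

Finite generation is a theorem of Birkar--Cascini--Hacon--McKernan \cite{BCHM} when $X$ is algebraic. In complex geometry it extends to compact K\"ahler manifolds \cite[Theorem 1.8]{Fuj}, but Wilson \cite{Wil} found a compact complex manifold for which it fails. Proper rigid spaces resemble non-K\"ahler manifolds in several respects. They include Hopf surfaces and elliptic surfaces with odd first Betti number \cite{Uen}, and they can violate Hodge symmetry even when they have projective reduction \cite{Pet}. One might therefore expect finite generation to require a $p$-adic substitute for the K\"ahler condition.

We show that it does not. For a normal $X$ and a $\Q$-divisor $\Delta$ on $X$, write
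\[R(X,\Delta)=\bigoplus_{m\geq0}H^0\big(X,\omega_X^{[m]}(\lfloor m\Delta\rfloor)\big).\]

\begin{thm}\label{main}
Let $X$ be a connected normal proper rigid analytic space over $K$, and $\Delta$ an effective $\Q$-divisor such that $(X,\Delta)$ is klt. Then
\begin{enumerate}
\item $R(X,\Delta)$ is a finitely generated $K$-algebra;
\item if $K$ is algebraically closed and $R(X,\Delta)\neq K$, there is a projective klt pair $(Y,\Gamma)$, with $Y$ smooth and $K_Y+\Gamma$ big, such that $R(X,\Delta)$ and $R(Y,\Gamma)$ have isomorphic Veronese subrings.
\end{enumerate}
\end{thm}

In the absence of a boundary this gives the following.

\begin{cor}\label{introcor}
Let $X$ be a connected smooth proper rigid space over an algebraically closed $K$, with some nonzero plurigenus. Then $\Proj R(X)$ is a normal projective variety with rational singularities, and the plurigenera of $X$ eventually agree with a quasi-polynomial.
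\end{cor}

The content of Theorem \ref{main} is the algebraization statement (2), from which (1) follows by \cite{BCHM}. As in the work of Fujino--Mori \cite{FM}, the variety $Y$ is a model of the base of the Iitaka fibration, and the boundary $\Gamma$ has to account for the fibers. In the algebraic and K\"ahler cases one builds $\Gamma$ from a polarized variation of Hodge structures, which shows that the moduli part of the fibration is a nef divisor on a suitable model. Our fibers carry no polarization. Nor can one simply pass to the special fiber of a formal model, since semipositivity of Hodge bundles fails in characteristic $p$ \cite{MB}.

What is available is the degeneration of the Hodge--de Rham spectral sequence, which holds for \emph{all} smooth proper rigid spaces \cite{Sch,BMS}. We apply it to cyclic covers of fiber powers of the Iitaka fibration. The outcome is that on each model of the base, the moduli part is a limit of divisors without fixed components (Proposition \ref{movable}). This is a statement in codimension one, and it does not say that the moduli part is pulled back from any one model.

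The rest of the proof does without such a model. Subadditivity of multiplier ideals lets us approximate the moduli part on all models at once by one rational pluricanonical form. The error at a divisor $E$ over the base is at most $\eps$ times the log discrepancy of $E$ (Theorem \ref{approx}). A Jacobian estimate shows that the klt condition on $X$ leaves a margin of exactly this shape (Lemma \ref{jacobian}), so the error does not change the ring.

\subsection{Previous results}
The reduction of finite generation to pairs of log general type is due to Fujino--Mori \cite{FM} for projective pairs and to Fujino \cite{Fuj} for K\"ahler pairs; see \cite[\S6]{Fuj} for an account of Wilson's example. The description of the moduli part by log canonical thresholds comes from Kawamata \cite{Kaw} and Ambro \cite{Amb}.

The classification theory of proper rigid spaces goes back to Ueno \cite{Uen}. Lyu--Murayama \cite{LM} established the relative minimal model program for \emph{projective} morphisms of rigid spaces in characteristic zero. The Iitaka fibration of a non-algebraic space is not projective, and we know of no earlier finite generation theorem for proper rigid spaces in general.

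Several of our tools are adapted from the algebraic theory. The vanishing theorem in \S\ref{secvan} is Koll\'ar's \cite{Kol}, and we prove it by the method of Esnault--Viehweg \cite{EV}. Fiber powers were introduced into such questions by Viehweg \cite{Vie} and were combined with vanishing in \cite{Kol}. Lemma \ref{uniform} is the valuative form of Demailly approximation found in \cite{DEL,BFJ,JM}.

\subsection{Outline}
In \S\ref{secrigid} we collect what we need from rigid geometry and compare log discrepancies on the source and target of a morphism. We prove the vanishing theorem in \S\ref{secvan}. In \S\ref{secmod} we construct the Iitaka fibration and prove the positivity of its moduli part, and in \S\ref{secapprox} we prove the approximation theorem. Theorem \ref{main} is deduced in \S\ref{secalg}. Some consequences, including Corollary \ref{introcor}, are given in \S\ref{secapp}.

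\subsection{Notation}
Except at the end of \S\ref{secalg}, we work over a complete algebraically closed extension $C$ of $\Q_p$. A \emph{manifold} is a connected smooth proper rigid space over $C$. Points are classical points, and ``general'' means outside a nowhere dense Zariski closed subset. Algebraic varieties are irreducible and are identified with their analytifications. Results about complex projective varieties apply over $C$ by the Lefschetz principle.

We abbreviate ``simple normal crossing'' to snc, and call a $\Q$-divisor snc if its support is. A line bundle on a manifold $X$ need not have a meromorphic section, so $K_X$ denotes the class of $\omega_X$ in $\Pic(X)\otimes\Q$ and $\simq$ denotes equality in this group. Two graded rings are \emph{equivalent} if they have isomorphic Veronese subrings, possibly of different indices.

\section{Divisors on rigid manifolds}\label{secrigid}

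\subsection{Foundations}\label{found}
We use the following facts freely.
\begin{enumerate}
\item Higher direct images of coherent sheaves under proper morphisms are coherent. Proper morphisms have Zariski closed images and admit Stein factorizations \cite{Kie}, \cite[\S9.6]{BGR}. Coherent cohomology of a proper space commutes with extension of the ground field \cite[Appendix A]{Con2}.
\item Coherent analytic sheaves on a projective variety, and maps between them, are algebraic \cite{Kop}. Hence so are closed subspaces and finite covers.
\item Affinoid algebras are excellent, and rigid spaces have irreducible components and normalizations \cite{Con1}.
\item Let $V$ be reduced and proper, with effective Cartier divisors $D_1,\dots,D_k$. There is a composite of blow-ups $V'\to V$ such that $V'$ is smooth and the exceptional locus together with the preimages of the $D_i$ is an snc divisor. It is an isomorphism over the locus where $V$ and the $D_i$ are smooth and the $D_i$ meet transversally \cite[\S1.1]{Tem}.
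\item A proper morphism from a smooth space to a reduced space is smooth over a dense Zariski open subset of the target \cite[\S2]{BH}.
\end{enumerate}

Applied to the universal member of a base point free linear system, (5) gives Bertini's theorem. Applied to maps to $\PP^1$, it shows that a meromorphic function on a manifold with zero differential is constant.

We also need generic base change. Let $f:X\to Y$ be a surjective morphism from a manifold to a smooth projective variety and $L$ a line bundle on $X$. A smooth fiber $X_y$ is cut out by a regular sequence, so the Koszul complex gives $R\Gamma(X_y,L)=Rf_*L\otimes^{\mathbf L}C(y)$. Thus $f_*L\otimes C(y)=H^0(X_y,L)$ for general $y$.

\subsection{Log discrepancies}
A \emph{modification} of a manifold $X$ is a composite of blow-ups $\mu:X'\to X$ with $X'$ a manifold. Any two modifications are dominated by a third. A \emph{divisor over $X$} is a prime divisor $w$ on a modification, identified with its strict transforms. We write $w(\cdot)$ for the order along $w$ of the pullback of a function, ideal or $\Q$-divisor.

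The crepant pullback of a $\Q$-divisor $\Theta$ on $X$ is $\Theta_{X'}=\mu^*\Theta-K_{X'/X}$. The log discrepancy $A_\Theta(w)$ is $1$ minus the coefficient of $w$ in $\Theta_{X'}$, and we write $A_X(w)$ when $\Theta=0$. For a divisor $E$ over a smooth variety $Y$ we similarly have $\ord_E$ and $A_Y(E)$. As usual, a normal pair $(X,\Delta)$ with $\Delta\geq0$ is klt if $K_X+\Delta$ is $\Q$-Cartier and the crepant pullback of $\Delta$ to a log resolution has coefficients $<1$.

Suppose that $T=\sum T_i$ is snc near a general point of the image of $w$ in $X$, and that $\Theta=\sum\theta_iT_i$. Logarithmic forms pull back to logarithmic forms, so $A_T(w)\geq0$. Equivalently,
\begin{equation}\label{lc}
A_\Theta(w)\geq\sum_i(1-\theta_i)\,w(T_i).
\end{equation}

\begin{lemma}\label{ideal}
Let $\Delta$ be an snc $\Q$-divisor on a manifold $X$ with coefficients in $[0,1)$, and $\mathfrak c$ a nonzero coherent ideal. Then $A_\Delta(w)>0$ for every divisor $w$ over $X$, and there is a constant $c$ with $w(\mathfrak c)\leq c\,A_\Delta(w)$ for every $w$.
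\end{lemma}
\begin{proof}
Let $\theta\in[0,1)$ bound the coefficients of $\Delta$. By \eqref{lc} we have $w(\Delta)\leq\theta A_X(w)$, so $A_\Delta(w)\geq(1-\theta)A_X(w)>0$. Now choose a modification $X'$ on which $\mathfrak c\,\O_{X'}=\O(-\sum c_iT_i)$ and $\Delta_{X'}=\sum\theta_iT_i$ with $\sum T_i$ snc. All $\theta_i$ are $<1$, and by \eqref{lc} we may take $c=\max c_i/(1-\theta_i)$.
\end{proof}

\subsection{Comparison with an algebraic base}
Let $f:X\to Y$ be a surjective morphism from a manifold of dimension $n$ to a smooth projective variety of dimension $d$. A divisor $w$ over $X$ \emph{lies over} a divisor $E$ over $Y$ if its restriction to the function field $C(Y)$ is $e(w)\ord_E$ for a positive integer $e(w)$. If $w$ is a prime divisor on a modification $X'$ mapping to a birational model $Y'$ that contains $E$, this just says that $w$ maps onto $E$. In that case $e(w)$ is the multiplicity of $w$ in the pullback of $E$.

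\begin{lemma}\label{zariski}
Every prime divisor $W\subset X$ with $f(W)\neq Y$ lies over a divisor over $Y$.
\end{lemma}
\begin{proof}
The restriction $v$ of $W$ to $C(Y)$ is a nontrivial integer-valued valuation. Put $Y^{(0)}=Y$. As long as the center of $v$ on $Y^{(i)}$ has codimension at least $2$, choose a birational morphism $Y^{(i+1)}\to Y^{(i)}$ of smooth projective varieties which is the blow-up of the center near its generic point. Then $v(K_{Y^{(i)}/Y})\geq i$.

The meromorphic map $X\dashrightarrow Y^{(i)}$ is a morphism at a general point of $W$. Hence, if $\eta$ generates $\omega_Y$ at the generic point of $f(W)$, the $d$-form $f^*\eta$ vanishes to order at least $i$ along $W$. This form is nonzero by generic smoothness. So the process stops, and the center is then a divisor.
\end{proof}

\begin{lemma}\label{jacobian}
Let $\Delta$ be as in Lemma \ref{ideal} and let $G$ be an effective $\Q$-divisor on $X$. There is a constant $c$ such that, whenever $w$ lies over $E$,
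\[e(w)A_Y(E)+w(G)\leq c\,A_\Delta(w).\]
\end{lemma}
\begin{proof}
Let $\mathfrak j\,\omega_X$ be the image of the wedge product $f^*\omega_Y\otimes\Omega_X^{n-d}\to\omega_X$. The ideal $\mathfrak j$ is nonzero by generic smoothness. Choose a smooth birational model $Y'\to Y$ containing $E$, and a modification $X'$ containing $w$ which maps to $Y'$. We work at a general point of $w$ and at its images.

In coordinates $t,y_2,\dots,y_d$ on $Y'$ with $E=\{t=0\}$, a local generator $\eta$ of $\omega_Y$ is a unit times
\[t^{A_Y(E)}\,\frac{dt}{t}\wedge dy_2\wedge\dots\wedge dy_d.\]
On $X'$ the function $t$ vanishes to order $e(w)$ along $w$, and $dt/t$ has a simple pole. So for each local holomorphic $(n-d)$-form $\beta$ on $X$, the pullback of $f^*\eta\wedge\beta$ to $X'$ vanishes to order at least $e(w)A_Y(E)-1$ along $w$. Therefore
\[e(w)A_Y(E)\leq A_X(w)+w(\mathfrak j)=A_\Delta(w)+w(\Delta)+w(\mathfrak j).\]
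Lemma \ref{ideal} bounds each of $w(\Delta)$, $w(\mathfrak j)$ and $w(G)$ by a fixed multiple of $A_\Delta(w)$.
\end{proof}

\section{A vanishing theorem}\label{secvan}

This section contains our only use of $p$-adic Hodge theory. The input is the following theorem, proved by Scholze \cite{Sch} over discretely valued fields and extended to $C$ by the spreading out method of Conrad--Gabber.

\begin{thm}[{\cite[Theorem 13.3(i)]{BMS}}]\label{degen}
The Hodge--de Rham spectral sequence of a smooth proper rigid space $Z$ over $C$ degenerates at $E_1$. In particular, if $Z$ has pure dimension $n$, then $H^1(Z,\omega_Z)\to\HH^{n+1}(Z,\Omega_Z^\bullet)$ is injective.
\end{thm}

\begin{lemma}\label{inject}
Let $X$ be a manifold and $B=\sum b_iT_i$ an snc $\Q$-divisor with $0<b_i<1$. Let $L$ be a line bundle with $L\simq B$, and $D$ a smooth divisor which is a union of some of the $T_i$. Then
\[H^1(X,\omega_X\otimes L)\to H^1(X,\omega_X\otimes L(D))\]
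is injective.
\end{lemma}
\begin{proof}
Put $n=\dim X$ and $T=\sum T_i$, and choose $s\in H^0(X,L^{\otimes N})$ with divisor $NB$. There is a unique integrable connection $\nabla$ on $L$ with logarithmic poles along $T$ for which $s$ is flat. Its residue along $T_i$ is $-b_i$. Consider the de Rham complex
\[\mathcal K^\bullet=\Omega_X^\bullet(\log T)\otimes L(-T),\qquad\text{with }\mathcal K^n=\omega_X\otimes L.\]

\step{1} The inclusion $\mathcal K^\bullet\subset\mathcal K^\bullet(D)$ is a quasi-isomorphism. Indeed, let $x$ be a local coordinate defining a component $T_i$ of $D$, and let $\iota$ be contraction with $x\,\partial/\partial x$. On the quotient complex, $\nabla\iota+\iota\nabla$ is multiplication by the residue of $L(D-T)$ along $T_i$. This residue is $-b_i\neq0$, so the quotient is acyclic.

\step{2} Let $\tau:Z\to X$ be a resolution of the normalized cyclic cover defined by $s$, and let $u\in H^0(Z,\tau^*L)$ be the tautological $N$th root of $s$. If $e$ is a local generator of $L(-T)$, the $N$th power of $\tau^*e/u$ has divisor $N\tau^*(T-B)$. So $\tau^*e/u$ is holomorphic and vanishes on $\tau^{-1}(T)$. Pullbacks of logarithmic forms have at most simple poles along $\tau^{-1}(T)$. As $u$ is flat, $\alpha\mapsto\tau^*\alpha/u$ is therefore a morphism of complexes
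\[\tau^{-1}\mathcal K^\bullet\to\Omega_Z^\bullet.\]

In degree $n$, its composite with multiplication by $u$ is the usual pullback $\omega_X\otimes L\to\tau_*\omega_Z\otimes L$. This is split by $1/N$ times the trace of top forms. (The trace is defined where $\tau$ is finite and flat, hence outside codimension two, and it extends since $X$ is normal.) Thus $\mathcal K^n\to\tau_*\omega_Z$ is split injective.

The map $H^1(X,\tau_*\omega_Z)\to H^1(Z,\omega_Z)$ is injective by the Leray spectral sequence. With Theorem \ref{degen} we conclude that $H^1(X,\mathcal K^n)\to\HH^{n+1}(Z,\Omega_Z^\bullet)$ is injective, and hence so is
\[H^1(X,\mathcal K^n)\to\HH^{n+1}(X,\mathcal K^\bullet)\cong\HH^{n+1}(X,\mathcal K^\bullet(D)).\]
The last map factors through $H^1(X,\mathcal K^n(D))$.
\end{proof}

\begin{prop}\label{vanish}
Let $f:X\to Y$ be a morphism from a manifold to a projective variety. Let $L$ be a line bundle with $L\simq B+f^*H$, where $B$ is snc with coefficients in $[0,1)$ and $H$ is an ample $\Q$-divisor. Then $H^i(Y,f_*(\omega_X\otimes L))=0$ for $i>0$.
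\end{prop}
\begin{proof}
We induct on $\dim X$. There is nothing to prove if $f(X)$ is a point. Put $\mathcal F=f_*(\omega_X\otimes L)$, and choose $N\geq2$ such that $NH$ is very ample and $\mathcal F(NH)$ has no higher cohomology. For general $A\in|NH|$, the divisor $D=f^*A$ is smooth and transverse to $B$, and $A$ contains no associated point of $R^1f_*(\omega_X\otimes L)$. Adjunction then gives an exact sequence
\[0\to\mathcal F\to\mathcal F(A)\to f_*(\omega_D\otimes L|_D)\to0.\]
The inductive hypothesis applies to each component of $D$, so $H^i(Y,\mathcal F)=0$ for $i\geq2$.

Since $L\simq B+D/N$, the Leray spectral sequence and Lemma \ref{inject} show that
\[H^1(Y,\mathcal F)\to H^1(X,\omega_X\otimes L)\to H^1(X,\omega_X\otimes L(D))\]
is injective. This composite factors through $H^1(Y,\mathcal F(A))=0$.
\end{proof}

\begin{cor}\label{generate}
Let $f:X\to Y$ be a morphism from a manifold to a smooth projective variety of dimension $d$, and let $A$ be very ample on $Y$. Let $\Theta$ be an snc $\Q$-divisor on $X$, with arbitrary coefficients, such that $K_X+\Theta\simq f^*P$ for an integral divisor $P$. Then
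\[f_*\O_X(-\lfloor\Theta\rfloor)\otimes\O_Y(P+(d+1)A)\]
is globally generated.
\end{cor}
\begin{proof}
For $j\geq1$ we have $\O_X(f^*(P+jA)-\lfloor\Theta\rfloor)=\omega_X\otimes L$ with $L\simq(\Theta-\lfloor\Theta\rfloor)+jf^*A$. By Proposition \ref{vanish} the sheaf in the statement is $0$-regular with respect to $A$.
\end{proof}

\section{Positivity for the Iitaka fibration}\label{secmod}

\subsection{First reductions}
We will work in the following situation.

\begin{setting}\label{setup}
Let $f:X\to Y_0$ be a surjective morphism from a manifold of dimension $n$ to a smooth projective variety of dimension $d\geq1$. Let $\Delta$ and $G$ be effective $\Q$-divisors on $X$, and $H$ an effective ample $\Q$-divisor on $Y_0$, such that
\begin{enumerate}
\item $\Delta+G$ is snc, $\lfloor\Delta\rfloor=0$ and $K_X+\Delta\simq G$;
\item $f^*H\leq G$;
\item $f_*\O_X(kG)$ has rank one for every $k\geq0$ with $kG$ integral.
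\end{enumerate}
\end{setting}

By (3) the fibers of $f$ are connected. Moreover, the section $1$ identifies the algebraic sheaf $f_*\O_X(kG)$ with a fractional ideal on $Y_0$, so that
\begin{equation}\label{rational}
H^0(X,kG)\subset C(Y_0).
\end{equation}

\begin{prop}\label{iitaka}
Let $X$ be a manifold and $\Delta$ an snc $\Q$-divisor with coefficients in $[0,1)$, and assume $R(X,\Delta)\neq C$. Then $R(X,\Delta)$ is equivalent either to a polynomial ring in one variable or to the ring of a pair as in Setting \ref{setup}.
\end{prop}
\begin{proof}
Let $X'\to X$ be a modification on which $\Delta_{X'}$ is snc. The negative part $\Delta_{X'}^-$ is exceptional, so replacing $(X,\Delta)$ by $(X',\Delta_{X'}^+)$ does not change the ring in sufficiently divisible degrees. We make such replacements freely.

Let $F$ be the field of ratios of elements of $R(X,\Delta)$ of the same degree. Let $d$ be the dimension of the span of the forms $dg$, $g\in F$, over the field of meromorphic functions. If $d=0$ then $F=C$, and we are in the first case.

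Otherwise choose a divisible $m$ such that the map given by $|m(K_X+\Delta)|$ has generic rank $d$, and resolve its base ideal. The image is a projective variety of dimension $d$. Take the Stein factorization, resolve its target, and modify $X$ again. We obtain $f:X\to Y_0$ with smooth connected general fiber, and $K_X+\Delta$ is $\Q$-linearly equivalent to an effective divisor plus the pullback of a big divisor. By Kodaira's lemma there are $G$ and $H$ with $K_X+\Delta\simq G\geq f^*H$. After one more modification $\mu$, with $G$ replaced by $\mu^*G+\Delta_{X'}^-$, conditions (1) and (2) hold.

It suffices to check (3) for sufficiently divisible $k$. For large and divisible $l$ the sheaf $f_*\O_X(kG)\otimes\O(lH)$ is globally generated, and its sections lie in $H^0(X,(k+l)G)\subset F$. By the definition of $d$, their differentials vanish along a general fiber, so they are constant on it. Generic base change shows that the rank is one.
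\end{proof}

\subsection{The moduli part}
We assume Setting \ref{setup} from now until the end of \S\ref{boundary}. Put
\[\Theta=\Delta-G.\]
Then $K_X+\Theta\simq0$ and $A_\Theta(w)=A_\Delta(w)+w(G)>0$. A \emph{model} is a smooth projective variety $Y$ with a birational morphism to $Y_0$. We fix a nonzero rational $d$-form $\eta_0$ on $Y_0$ and let $K_Y$ be its divisor on $Y$.

\begin{defn}
A \emph{preparation} over a model $Y$ consists of a modification $\mu:V\to X$, a morphism $g:V\to Y$ lifting $f$, and a reduced divisor $\Sigma\subset Y$, such that
\begin{enumerate}
\item $T=\Supp\mu^*(\Delta+G)\cup g^{-1}(\Sigma)$ is snc;
\item over $U=Y\smallsetminus\Sigma$, the map $\mu$ is an open immersion, and $V$ and all intersections of components of $T$ are smooth over $U$.
\end{enumerate}
\end{defn}

Preparations exist. By generic smoothness we can choose $\Sigma$ so that $U\to Y_0$ is an open immersion and (2) holds for $X\times_{Y_0}U$. We then resolve the closure of this space in $X\times_{Y_0}Y$ without changing it over $U$.

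\begin{defn}
For a divisor $E$ over $Y_0$, let
\[\lambda(E)=\inf\left\{\frac{A_\Theta(w)}{e(w)}\ :\ w\text{ lies over }E\right\}.\]
\end{defn}

\begin{lemma}\label{computed}
Let $g:V\to Y$ be a preparation and $E\subset Y$ a prime divisor. The infimum $\lambda(E)$ is attained by a prime divisor of $V$ mapping onto $E$. In particular it is rational, and it equals $1$ if $E\not\subset\Sigma$.
\end{lemma}
\begin{proof}
Let $W_j$ be the prime divisors of $V$ mapping onto $E$, and let $a=\min_j A_\Theta(W_j)/e(W_j)$. The divisor $T+g^*E$ is snc over a general point of $E$. If $w$ lies over $E$, its image in $V$ maps onto $E$. Since the coefficients of $\Theta_V$ are $<1$, \eqref{lc} gives
\[A_\Theta(w)\geq\sum_jA_\Theta(W_j)\,w(W_j)\geq a\sum_je(W_j)\,w(W_j)=a\,e(w).\]
If $E\not\subset\Sigma$, then $A_\Theta(W_j)=e(W_j)=1$.
\end{proof}

On each model $Y$ we may therefore define $\Q$-divisors
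\[\Lambda_Y=\sum_{E\subset Y}(\lambda(E)-1)E,\qquad M_Y=\Lambda_Y-K_Y.\]
In the language of \cite{Amb}, $-\Lambda_Y$ is the discriminant and $M_Y$ the moduli part of $(X,\Theta)$. Both are compatible with pushforward between models.

\begin{prop}\label{movable}
Let $Y$ be a model, $A$ a very ample divisor on $Y$, and $r\geq1$ an integer with $r\Lambda_Y$ integral. Then the linear system $|rM_Y+K_Y+(d+1)A|$ is nonempty and has no fixed component.
\end{prop}
\begin{proof}
Fix a preparation $g:V\to Y$. As $K_V+\Theta_V\simq0$, for some $m$ there is a meromorphic section $\sigma$ of $\omega_{V/Y}^{\otimes m}$ with
\[\Div\sigma=-m(\Theta_V+g^*K_Y).\]

\step{1} We construct the fiber powers. The $r$-fold fiber product of $V$ over $Y$ is smooth with connected fibers over $U$. Let $V_r$ be a resolution of the closure of this part, with projections $p_i:V_r\to V$ and $g_r:V_r\to Y$. We choose it to be an isomorphism over $U$ and such that $T_r=\bigcup_ip_i^{-1}(T)$ is snc.

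Over $U$ we have $\omega_{V_r/Y}=\bigotimes_ip_i^*\omega_{V/Y}$. This identification is meromorphic on $V_r$, because both line bundles receive maps from the coherent sheaf $\bigotimes_ip_i^*\Omega_{V/Y}^{n-d}$ which are isomorphisms over $U$. So $\sigma_r=\bigotimes_ip_i^*\sigma$ is a meromorphic section of $\omega_{V_r/Y}^{\otimes m}$. Define $\Theta_r$ by
\[\Div\sigma_r=-m(\Theta_r+r\,g_r^*K_Y).\]
Over $U$ we have $\Theta_r=\sum_ip_i^*\Theta_V$. Hence $\Theta_r$ is supported on $T_r$, and
\begin{equation}\label{adjoint}
K_{V_r}+\Theta_r\simq(1-r)\,g_r^*K_Y.
\end{equation}

\step{2} The sheaf $\mathfrak a_r=g_{r*}\O_{V_r}(-\lfloor\Theta_r\rfloor)$ has rank one. Indeed, on $X$ we have $0\leq-\lfloor\Theta\rfloor\leq kG$ for large $k$. By Setting \ref{setup}(3), the only sections of $\O(-\lfloor\Theta_V\rfloor)$ on a general fiber $V_y$ are the constants. The divisors $p_i^*\Theta_V$ have no common component on $V_y^r$, so a section of $\O(-\lfloor\Theta_r\rfloor)$ on $V_y^r$ is constant in each variable, and hence constant. We use the function $1$ to regard $\mathfrak a_r$ as a fractional ideal on $Y$.

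\step{3} Let $E\subset Y$ be a prime divisor and write $\lambda=\lambda(E)$. For a prime divisor $W\subset V_r$ mapping onto $E$, let $\theta_W$ and $e_W$ be its coefficients in $\Theta_r$ and $g_r^*E$. We claim that
\begin{equation}\label{threshold}
\min_W\frac{1-\theta_W}{e_W}=1+r(\lambda-1).
\end{equation}
Both sides are $1$ if $E\not\subset\Sigma$, so assume $E\subset\Sigma$.

Shrink $Y$ around the generic point of $E$, so that $\Sigma=E=\{t=0\}$ for coordinates $t,y_2,\dots,y_d$, and so that all strata of $T$ and $T_r$ lying above $E$ are smooth over $E$. At a point of $V$ above $E$, the form $dt/t$ has a nonzero residue, and $dy_2,\dots,dy_d$ are independent on the smallest stratum through the point. These $d$ forms therefore span a subbundle of $\Omega_V^1(\log T)$. The quotient is locally free of rank $n-d$, with determinant
\[\omega^{\log}=\omega_{V/Y}(T-g^*E).\]
The same holds on $V_r$, with determinant $\omega_r^{\log}=\omega_{V_r/Y}(T_r-g_r^*E)$. Pulling back logarithmic forms and taking wedge products gives a holomorphic map
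\[\bigotimes_ip_i^*\omega^{\log}\to\omega_r^{\log}\]
which extends the identification of Step 1. Let $Z\geq0$ be its divisor.

Put $\Xi=T-\Theta_V-\lambda g^*E$. By Lemma \ref{computed}, $\Xi$ is effective and has coefficient zero along some prime divisor $W_0$ mapping onto $E$. As a section of $(\omega^{\log})^{\otimes m}$, the section $\sigma$ has divisor $m\big(\Xi+g^*((\lambda-1)E-K_Y)\big)$. Computing the divisor of $\sigma_r$ as a section of $(\omega_r^{\log})^{\otimes m}$ in two ways, we find
\begin{equation}\label{compare}
T_r-\Theta_r-\big(1+r(\lambda-1)\big)g_r^*E=Z+\sum_ip_i^*\Xi.
\end{equation}
The right side is effective, which proves the inequality $\geq$ in \eqref{threshold}.

For equality, let $x$ be a general point of $W_0$. There are formal coordinates $u,y_2,\dots,y_d,z_1,\dots,z_{n-d}$ at $x$ with $t=u^e$, and $\omega^{\log}$ is generated by $dz_1\wedge\dots\wedge dz_{n-d}$. At $(x,\dots,x)$ the fiber product is given by $(u^{(1)})^e=\dots=(u^{(r)})^e$. Its branch $u^{(1)}=\dots=u^{(r)}$ gives a smooth point of the normalization, and $u^{(1)}=0$ defines a prime divisor through this point which maps onto $E$. Let $W$ be the corresponding divisor on $V_r$. Along $W$ the bundle $\omega_r^{\log}$ is generated by the product of all the $dz_j^{(i)}$, so $W$ does not occur in $Z$. It does not occur in any $p_i^*\Xi$ either, as $x\notin\Supp\Xi$. Now \eqref{compare} proves \eqref{threshold}.

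\step{4} At the generic point of $E$, the function $t^k$ lies in $\mathfrak a_r$ if and only if $ke_W\geq\lfloor\theta_W\rfloor$ for all $W$ mapping onto $E$. This is equivalent to $k>-(1-\theta_W)/e_W$ for all such $W$. By \eqref{threshold} and the integrality of $r\Lambda_Y$, it says that $k\geq-r(\lambda(E)-1)$. Hence $\mathfrak a_r\subset\O_Y(r\Lambda_Y)$, with equality in codimension one. By \eqref{adjoint} and Corollary \ref{generate}, the subsheaf
\[\mathfrak a_r\otimes\O_Y\big((1-r)K_Y+(d+1)A\big)\subset\O_Y\big(rM_Y+K_Y+(d+1)A\big)\]
is globally generated, and the proposition follows.
\end{proof}

\section{Approximation by a pluricanonical form}\label{secapprox}

Proposition \ref{movable} controls one divisor at a time. We now convert it into a statement about all divisors simultaneously. For a nonzero rational $m$-canonical form $\eta$ on $Y_0$, let $\Div_Y\eta$ denote $1/m$ times its divisor on a model $Y$. Define numbers $\ell_\eta(E)$, which do not depend on the model, by
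\[\Div_Y\eta=\sum_{E\subset Y}(\ell_\eta(E)-1)E.\]

\begin{thm}\label{approx}
Let $Y_1$ be a model and $\eps>0$ a rational number. There is a nonzero rational pluricanonical form $\eta$ on $Y_0$ such that
\begin{enumerate}
\item $\ell_\eta(E)\geq\lambda(E)-\eps A_{Y_0}(E)$ for every divisor $E$ over $Y_0$;
\item $\ell_\eta(E)\leq\lambda(E)+\eps\ord_E(H)$ for every prime divisor $E\subset Y_1$.
\end{enumerate}
\end{thm}

The uniformity comes from the following algebraic lemma; compare \cite[\S2]{JM}.

\begin{lemma}\label{uniform}
Let $Y$ be a smooth projective variety and $L$ a $\Q$-divisor which is $\Q$-linearly equivalent to an effective one. For a divisor $E$ over $Y$ put
\[s(E)=\inf\{\ord_E(P):0\leq P\simq L\}.\]
For every $\eps>0$ there is an effective $P\simq L$ with $\ord_E(P)\leq s(E)+\eps A_Y(E)$ for all $E$.
\end{lemma}
\begin{proof}
Choose an integer $q\geq2/\eps$ with $qL$ integral and $|qL|\neq\emptyset$. Let $\mathfrak b_k$ be the base ideal of $|kqL|$, and let $\J=\J(\|qL\|)$ be the asymptotic multiplier ideal. By subadditivity \cite{DEL}, \cite[\S\S11.1--11.2]{Laz}, we have
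\[\mathfrak b_k\subset\J(\|kqL\|)\subset\J^k\]
for all $k$. Therefore $\ord_E(\J)\leq q\,s(E)$.

Fix $k$ with $\J=\J(\mathfrak b_k^{1/k})$. The definition of the multiplier ideal gives, for every $E$,
\[\tfrac1k\ord_E(\mathfrak b_k)<\ord_E(\J)+A_Y(E)\leq q\,s(E)+A_Y(E).\]
Let $S\in|kqL|$ be general. On a log resolution $Y'$ of $\mathfrak b_k$, its pullback is the fixed part plus a smooth divisor $S'$. We have $\ord_E(S')\leq A_{Y'}(E)\leq A_Y(E)$, so $\ord_E(S)\leq\ord_E(\mathfrak b_k)+A_Y(E)$. Take $P=S/(kq)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Write $H_Y$ for the pullback of $H$ to a model $Y$, and put
\[L=M_{Y_1}+\eps H_{Y_1},\qquad\varphi(E)=A_{Y_1}(E)+\ord_E(\Lambda_{Y_1})-\lambda(E).\]
For any morphism of models $\pi:Y\to Y_1$ we have
\begin{equation}\label{defect}
\pi^*M_{Y_1}=M_Y+\sum_{E\subset Y}\varphi(E)E.
\end{equation}

We first show that $L$ is $\Q$-linearly equivalent to an effective divisor and that $s(E)\leq\varphi(E)$ for all $E$. Choose $\pi:Y\to Y_1$ with $E\subset Y$, and a very ample $A$ on $Y$. Since $H_Y$ is big, there are $r_0$ and an effective $F$ with $r_0\eps H_Y\simq K_Y+(d+1)A+F$. For large and divisible $r$, Proposition \ref{movable} gives $S_r\in|rM_Y+K_Y+(d+1)A|$ not containing $E$. Since $H_Y$ is semiample, there is also an effective $S_r'\simq(r-r_0)\eps H_Y$ not containing $E$. Thus
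\[P_r=\tfrac1r(S_r+S_r'+F)\simq M_Y+\eps H_Y\]
is effective, and its coefficient along $E$ tends to $0$. The divisor $\pi_*P_r\simq L$ is effective, and by \eqref{defect} its pullback to $Y$ is $P_r+\sum_{E'}\varphi(E')E'$. Letting $r\to\infty$ gives $s(E)\leq\varphi(E)$.

By Lemma \ref{uniform} there is an effective $P\simq L$ with $\ord_E(P)\leq\varphi(E)+\eps A_{Y_1}(E)$ for all $E$. The divisor $\Lambda_{Y_1}+\eps H_{Y_1}-P$ is $\Q$-linearly equivalent to $K_{Y_1}$, so it equals $\Div_{Y_1}\eta$ for some rational pluricanonical form $\eta$. For every $E$,
\[\ell_\eta(E)=A_{Y_1}(E)+\ord_E(\Div_{Y_1}\eta)=\lambda(E)+\eps\ord_E(H)+\varphi(E)-\ord_E(P).\]
This gives (1), because $H\geq0$ and $A_{Y_1}\leq A_{Y_0}$. It gives (2), because $P\geq0$ and $\varphi(E)=0$ for $E\subset Y_1$.
\end{proof}

\section{Algebraicity of canonical rings}\label{secalg}

\subsection{Construction of the boundary}\label{boundary}

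\begin{thm}\label{algebraic}
Assume Setting \ref{setup}. For every sufficiently small rational $\eps>0$ there are a model $Y$, an snc $\Q$-divisor $\Gamma$ on $Y$ with coefficients in $[0,1)$, and a big $\Q$-divisor $D\simq K_Y+\Gamma$, such that
\[H^0(Y,kD)=H^0\big(X,k(1+\eps)G\big)\]
as subspaces of $C(Y_0)$ for all sufficiently divisible $k$.
\end{thm}
\begin{proof}
Let $c$ be the constant of Lemma \ref{jacobian} for $f:X\to Y_0$, and take $\eps$ with $\eps c<1$.

\step{1} We define $Y$, $D$ and $\Gamma$. A prime divisor of $X$ whose image has codimension at least $2$ lies above the locus where $f$ is not smooth, so there are only finitely many such divisors. By Lemma \ref{zariski} there is a model $Y_1$ such that every prime divisor of $X$ not dominating $Y_0$ lies over a prime divisor of $Y_1$. Let $\eta$ be the form given by Theorem \ref{approx} for $Y_1$ and $\eps$.

Choose a divisor $\Sigma_0\subset Y_0$ containing the support of $\Div_{Y_0}\eta$ and the images of the components of $G$ that do not dominate $Y_0$. Let $Y$ be a model dominating $Y_1$ on which the preimage of $\Sigma_0$ and the exceptional locus over $Y_0$ together form an snc divisor $S$. Take a preparation $V\to Y$. For a prime divisor $E\subset Y$ put
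\[\delta(E)=\min\left\{\frac{W(G)}{e(W)}\ :\ W\subset V\text{ a prime divisor mapping onto }E\right\}.\]
If $E\not\subset S$ then $\delta(E)=0$ and $\ell_\eta(E)=1$. Define
\[D=\sum_{E\subset Y}D_E\,E,\qquad D_E=\max\{(1+\eps)\delta(E),\ \ell_\eta(E)-1\},\]
and $\Gamma=D-\Div_Y\eta$. Then $\Gamma$ is effective and supported on $S$, and $K_Y+\Gamma\simq D$. Since $G\geq f^*H$ we have $\delta(E)\geq\ord_E(H)$, so $D$ is big.

\step{2} The coefficients of $\Gamma$ are $<1$. This amounts to $\ell_\eta(E)>(1+\eps)\delta(E)$ for all $E\subset Y$. Let $W\subset V$ compute $\lambda(E)$ as in Lemma \ref{computed}. By Theorem \ref{approx}(1) and Lemma \ref{jacobian},
\begin{align*}
e(W)\,\ell_\eta(E)&\geq A_\Delta(W)+W(G)-\eps\,e(W)A_{Y_0}(E)\\
&\geq(1-\eps c)A_\Delta(W)+(1+\eps)W(G)\\
&>(1+\eps)\,e(W)\,\delta(E).
\end{align*}

\step{3} We compare sections. Let $h\in H^0(X,k(1+\eps)G)$ be nonzero. It lies in $C(Y_0)$ by \eqref{rational}. For each $W\subset V$ mapping onto $E$ we have $e(W)\ord_E(h)\geq-k(1+\eps)W(G)$. Hence $\ord_E(h)\geq-k(1+\eps)\delta(E)\geq-kD_E$, and $h\in H^0(Y,kD)$.

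Conversely, let $h\in H^0(Y,kD)$ be nonzero and let $W$ be a prime divisor of $X$. We must show that $W(h)\geq-k(1+\eps)W(G)$. If $W$ dominates $Y_0$ then $W(h)=0$. Otherwise $W$ lies over a prime divisor $E$ of $Y_1$, which we also view on $Y$, and it is enough to prove
\[e(W)D_E\leq(1+\eps)W(G).\]
The strict transform of $W$ on $V$ maps onto $E$, so $e(W)\delta(E)\leq W(G)$. For the other term of the maximum, note that $A_\Delta(W)\leq1\leq e(W)$ because $\Delta$ is effective, and that $e(W)\ord_E(H)=W(f^*H)\leq W(G)$. Theorem \ref{approx}(2) and the definition of $\lambda$ then give
\begin{align*}
e(W)(\ell_\eta(E)-1)&\leq A_\Delta(W)+W(G)+\eps\,e(W)\ord_E(H)-e(W)\\
&\leq(1+\eps)W(G).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Recall that a graded domain $R$ is finitely generated as soon as a Veronese subring $R^{(m)}$ is. Indeed, each module $\bigoplus_jR_{i+jm}$ is either zero or isomorphic to an ideal of $R^{(m)}$. The ring $R(X,\Delta)$ is a domain, and it is equivalent to $R(X',\Delta_{X'}^+)$ for a log resolution $X'$. So for both statements we may assume that $X$ is smooth and that $\Delta$ is snc with coefficients in $[0,1)$.

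Suppose first that $K=C$ is algebraically closed and $R(X,\Delta)\neq C$. In the first case of Proposition \ref{iitaka} we take $Y$ to be a point. In the second case, the equalities of Theorem \ref{algebraic} are compatible with multiplication, so $R(X,\Delta)$ is equivalent to $R(Y,\Gamma)$. This proves (2). The log canonical ring of a projective klt pair is finitely generated \cite[Corollary 1.1.2]{BCHM}, so (1) holds over $C$.

For general $K$, let $C$ be its completed algebraic closure. Then $R(X,\Delta)\otimes_KC$ is the product of the corresponding rings for the finitely many connected components of $X_C$, and hence is finitely generated. Finite generation descends along field extensions. \qed

\begin{remark}
The residue characteristic was used only through Theorem \ref{degen}. That theorem was applied to cyclic covers of the fiber powers $V_r$ and of their iterated hyperplane sections over $Y$. It is thus essential that it holds for all smooth proper rigid spaces, and this is the step that is unavailable for compact complex manifolds.
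\end{remark}

\section{Applications}\label{secapp}

In this section $(X,\Delta)$ is a klt pair with $X$ a connected normal proper rigid space over $C$.

\subsection{Canonical models}
Corollary \ref{introcor} is a special case of the following.

\begin{cor}\label{model}
Assume $R(X,\Delta)\neq C$, and put $X_{\mathrm{can}}=\Proj R(X,\Delta)$.
\begin{enumerate}
\item $X_{\mathrm{can}}$ is a normal projective variety, and $(X_{\mathrm{can}},B)$ is klt for some effective $\Q$-divisor $B$. In particular $X_{\mathrm{can}}$ has rational singularities.
\item The function $m\mapsto\dim R(X,\Delta)_m$ agrees with a quasi-polynomial for large $m$.
\item There are a resolution $\mu:X'\to X$, a morphism $g:X'\to X_{\mathrm{can}}$, an ample $\Q$-divisor $A$ and an effective $\Q$-divisor $N$ with $\mu^*(K_X+\Delta)\simq g^*A+N$, such that $mN$ is the fixed part of $|m\mu^*(K_X+\Delta)|$ for all sufficiently divisible $m$.
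\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{main}(2) we have $X_{\mathrm{can}}=\Proj R(Y,\Gamma)$ for a projective klt pair, for which (1) is \cite[Theorem 1.5]{Fuj}. Part (2) holds for the Hilbert function of any finitely generated graded algebra with degree zero part $C$. For (3), choose a divisible $m$ such that the $m$th Veronese subring is generated in degree one, and let $\mu$ resolve $X$ and the base ideal of $|m(K_X+\Delta)|$.
\end{proof}

\subsection{Bases of Calabi--Yau fibrations}

\begin{cor}
Let $f:X\to Z$ be a morphism to a normal projective variety with $f_*\O_X=\O_Z$. Suppose that $K_X+\Delta\simq f^*D$ for a $\Q$-Cartier $\Q$-divisor $D$. Then $(Z,B)$ is klt for some effective $\Q$-divisor $B$.
\end{cor}
\begin{proof}
Choose a very ample $A$ with $D+A$ ample, and a general $A'\in|2A|$. By Bertini's theorem on a log resolution, $(X,\Delta+\frac12f^*A')$ is klt. Its log canonical ring is equivalent to the section ring of $D+A$, so its canonical model is $Z$. Now apply Corollary \ref{model}(1).
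\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Amb]{Amb} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

\bibitem[BH]{BH} B. Bhatt and D. Hansen, \emph{The six functors for Zariski-constructible sheaves in rigid geometry}, Compos. Math. \textbf{158} (2022), 437--482.

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{128} (2018), 219--397.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. \textbf{261}, Springer, 1984.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 449--494.

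\bibitem[Con1]{Con1} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier \textbf{49} (1999), 473--541.

\bibitem[Con2]{Con2} B. Conrad, \emph{Relative ampleness in rigid geometry}, Ann. Inst. Fourier \textbf{56} (2006), 1049--1126.

\bibitem[DEL]{DEL} J.-P. Demailly, L. Ein and R. Lazarsfeld, \emph{A subadditivity property of multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar \textbf{20}, Birkh\"auser, 1992.

\bibitem[Fuj]{Fuj} O. Fujino, \emph{Some remarks on the minimal model program for log canonical pairs}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015), 149--192; arXiv:1309.3015.

\bibitem[FM]{FM} O. Fujino and S. Mori, \emph{A canonical bundle formula}, J. Differential Geom. \textbf{56} (2000), 167--188.

\bibitem[JM]{JM} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

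\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998), 893--899.

\bibitem[Kie]{Kie} R. Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. \textbf{2} (1967), 191--214.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. (2) \textbf{123} (1986), 11--42.

\bibitem[K\"op]{Kop} U. K\"opf, \emph{\"Uber eigentliche Familien algebraischer Variet\"aten \"uber affinoiden R\"aumen}, Schr. Math. Inst. Univ. M\"unster (2) \textbf{7} (1974).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Ergeb. Math. Grenzgeb. \textbf{49}, Springer, 2004.

\bibitem[LM]{LM} S. Lyu and T. Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.

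\bibitem[MB]{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque \textbf{86} (1981), 109--140.

\bibitem[Pet]{Pet} A. Petrov, \emph{Rigid-analytic varieties with projective reduction violating Hodge symmetry}, Compos. Math. \textbf{157} (2021), 625--640.

\bibitem[Sch]{Sch} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013), e1.

\bibitem[Tem]{Tem} M. Temkin, \emph{Functorial desingularization over $\Q$: boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018), 455--504.

\bibitem[Uen]{Uen} K. Ueno, \emph{Compact rigid analytic spaces with special regard to surfaces}, in Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10} (1987), 765--794.

\bibitem[Vie]{Vie} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, in Algebraic varieties and analytic varieties, Adv. Stud. Pure Math. \textbf{1} (1983), 329--353.

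\bibitem[Wil]{Wil} P. M. H. Wilson, \emph{On the canonical ring of algebraic varieties}, Compositio Math. \textbf{43} (1981), 365--385.

\end{thebibliography}

\end{document}
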